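\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Stationarity of helically symmetric and time-periodic vacuum
spacetimes with arbitrarily slow power-law fall-off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vacuum metrics which are periodic in time, in particular those with a
helical Killing vector, are studied near spatial infinity. The metric is
assumed to have bounded derivatives and to approach the Minkowski metric
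like $r^{-q}$ for some $q>0$. No asymptotic expansion, finite mass or null
infinity is assumed, so that standing waves are admitted. It is shown that
every such metric is exactly stationary near infinity, and also
axisymmetric in the helical case. Consequently the oscillatory $1/r$
radiation terms of the linearized theory cannot occur in a solution of the
full equations which tends to the Minkowski metric in this sense. The proof
combines a gauge adapted to the holonomy over one period, a virial identity
for the time-averaged equations, and a Carleman estimate. Together with
recent results on stationary black holes it implies that a regular analytic
vacuum black hole spacetime with a helical Killing vector and this fall-off
has a Kerr exterior, and thus cannot describe a binary.
\end{abstract}

\section{Introduction}

Two widely separated black holes lose energy so slowly that their orbit
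stays nearly circular for many revolutions. Following Blackburn and
Detweiler \cite{BD}, this stage is often modeled by a spacetime in which
incoming waves compensate the loss exactly. Such a spacetime has a helical
Killing vector, which far from the holes reads
$\xi=\partial_t+\Omega\partial_\phi$ with a constant $\Omega\neq0$, see
\cite{FUS}. Its metric is periodic in $t$ with period $2\pi/|\Omega|$.

Klein \cite{klein} reduced the Einstein equations with respect to $\xi$ and
constructed formal solutions at the horizons and at the light cylinder; see
\cite{KZ} for recent numerical steps in this program. Assuming that the
metric tends to the Minkowski metric, he found from the linearized
equations terms of the form $e^{im(\phi-\Omega t\pm\Omega r)}/r$, which
obstruct the definition of a mass and of a smooth null infinity. He left
open whether solutions with two regular horizons exist, and whether their
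metric can tend to the Minkowski metric. A negative answer to the second
question is suggested by the linearly growing energy of a standing wave
\cite{BD,FUS} and by spherical null dust models \cite{gergely}.

Time-periodic vacuum fields have been studied since Papapetrou \cite{papa}.
Gibbons and Stewart \cite{GS} and Bi\v c\'ak, Scholtz and Tod \cite{BST}
obtained a Killing vector for metrics which are analytic up to null
infinity. The strongest result known to us is due to Alexakis and Schlue
\cite{AS}, who proved stationarity near infinity without analyticity. They
assume that the metric has a complete expansion in powers of $1/r$ with
Kerr data at leading order, and that the discrete isometry extends to null
infinity as a translation. These hypotheses exclude the oscillating terms
of \cite{klein} from the outset. The known theorems thus do not apply to
the spacetimes for which the helical approximation was introduced.

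The aim of the present paper is to remove these hypotheses. We consider a
smooth vacuum metric $g$ on $\RR\times\{x\in\RR^3: r=|x|>R_0\}$ whose
cartesian components are periodic in $t$ and satisfy
\begin{equation}\label{H}
 g_{\mu\nu}-\eta_{\mu\nu}=O(r^{-q})\ \text{ for some } q>0,
 \qquad
 \sup|\partial^\alpha g_{\mu\nu}|<\infty\ \text{ for all }\alpha ,
\end{equation}
where $\eta$ is the Minkowski metric. Nothing is assumed about the sources
in $r\le R_0$. We prove that $g$ is stationary for large $r$
(Theorem~\ref{main}), and in addition axisymmetric if it has a helical
Killing vector (Theorem~\ref{helical}). We then show that there is no
regular analytic binary black hole spacetime with a helical Killing vector
satisfying (\ref{H}) (Theorem~\ref{global}).

For $q\le1$ the result is a nonlinear effect. The theorems of Rellich and
Kato \cite{rellich,kato} exclude periodic linear waves only if they decay
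faster than $1/r$, and the linearized Einstein equations do have standing
wave solutions of order $1/r$. We pass this threshold by using that the
oscillating part of $g$ acts as a source of positive energy for the time
average of $g$. This source is Isaacson's tensor \cite{isaacson}, used here
with error bounds instead of a high-frequency limit. Its conservation law,
tested with a vector field of Morawetz type \cite{morawetz}, then gives
decay faster than any power. The main obstacle is that the waves might
concentrate in thin beams, whose own gravitational force has no useful
pointwise bound. We control this force in an integrated sense. The final
step couples a wave equation for the curvature to transport equations, an
idea taken from \cite{AIK,IK} and also used in \cite{AS}.

In section 2 we fix the gauge. In section 3 we derive the averaged
equations and estimate the self-force. Stationarity near infinity is proved
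in section 4 and applied to black holes in section 5. Section 6 lists what
remains open.

\section{Time averages and gauge conditions}

We scale the period to $1$ and regard $t=x^0$ as a coordinate on a circle
when integrating. Greek indices and the frame indices $a,b,c,d$ run from
$0$ to $3$, the indices $i,j,k$ from $1$ to $3$. All statements in sections
2 to 4 are meant for sufficiently large $r$. For smooth periodic functions
we write
\[
 u\in\cO(a)\ \text{ if }\ |\partial^\alpha u|\lesssim r^{-a},\qquad
 u\in\cS(a)\ \text{ if }\ |\partial^\alpha u|\lesssim r^{-a-|\alpha|}
\]
for all $\alpha$, with constants depending on $\alpha$, and
$\cO(\infty)=\bigcap_a\cO(a)$. By interpolation on unit balls, (\ref{H})
implies $g-\eta\in\cO(q/2)$. Decreasing $q$ we may thus assume
$g-\eta\in\cO(q)$ with $0<q<1$.

The average over a period at fixed $x$ is denoted by $\langle u\rangle$,
and we put
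\[
 |u|_m^2(x)=\sum_{|\alpha|\le m}\langle|\partial^\alpha u|^2\rangle ,
\]
where $t$-derivatives are included. Wirtinger's inequality gives
\begin{equation}\label{wirt}
 |u|_m\le|\partial_tu|_m\qquad\text{if }\langle u\rangle=0 .
\end{equation}

Even a flat metric can oscillate in the given coordinates, so we first have
to find the right time lines. For an orthonormal frame $E_a$ we denote the
dual coframe by $\theta^a=\theta^a_\mu dx^\mu$ and the connection forms by
$\omega^a{}_b=\omega_\mu{}^a{}_b\,dx^\mu$, with
$\nabla E_b=\omega^a{}_bE_a$. The following gauge is the analog, for the
Cartan connection $(\theta,\omega)$, of the static gauge of thermal
Yang--Mills theory \cite{weiss}.

\begin{proposition}\label{frame}
After a change of coordinates $\Psi$ with $\Psi-\mathrm{id}\in\cO(q)$,
there is a periodic orthonormal coframe with
$\theta^a_\mu-\delta^a_\mu\in\cO(q)$ for which
\begin{equation}\label{static}
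 v^a:=\theta^a_0\quad\text{and}\quad F^a{}_b:=\omega_0{}^a{}_b
 \quad\text{are independent of }t .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathring E_a$ be the Gram--Schmidt orthonormalization of the
coordinate frame, and let $e_0=(1,0,0,0)$. For constant
$(v,F)\in\RR^4\times\mathfrak{so}(1,3)$ close to $(e_0,0)$ we solve
\begin{equation}\label{ode}
 \dot\gamma=v^aE_a,\quad \nabla_{\dot\gamma}E_b=F^a{}_bE_a,\qquad
 \gamma(0)=(0,x),\quad E_a(0)=\mathring E_a .
\end{equation}
The frame stays orthonormal, so that $E_b(1)=\Lambda^a{}_b\mathring E_a$
with a Lorentz matrix $\Lambda$. Put
$\mathcal F_x(v,F)=(\gamma(1)-\gamma(0),\Lambda)$. For the Minkowski metric
this map is
\[
 \mathcal F(v,F)=\Bigl(\int_0^1e^{sF}v\,ds,\ e^F\Bigr).
\]
It sends $(e_0,0)$ to $(e_0,I)$, and its differential there,
$(\dot v,\dot F)\mapsto(\dot v+\frac12\dot Fe_0,\dot F)$, is invertible.
The coefficients of (\ref{ode}) differ from the flat ones by $\cO(q)$.
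Hence $\mathcal F_x-\mathcal F$ and all its derivatives in $(x,v,F)$ are
$O(r^{-q})$. The implicit function theorem yields
$(v(x),F(x))\in(e_0,0)+\cO(q)$ with $\mathcal F_x(v,F)=(e_0,I)$.

For this choice the data at parameter $1$ are the translates of the initial
data. Since $g$ is periodic, the solution satisfies
$\gamma_x(t+1)=\gamma_x(t)+e_0$, and its frame is periodic. Let
$\Psi(t,x)=\gamma_x(t)$. Then $\Psi-\mathrm{id}\in\cO(q)$, so $\Psi$ is a
diffeomorphism between neighborhoods of infinity. In the new coordinates
$\partial_t=\dot\gamma$, and (\ref{ode}) is the assertion (\ref{static}).
\end{proof}

In these coordinates we split the metric into its mean and its oscillating
part,
\[
 g=\bar g+p,\qquad \bar g=\langle g\rangle .
\]
Transformations $x^\mu\to x^\mu+w^\mu(x)$ with $t$-independent $w$ preserve
$\partial_t$, this splitting and (\ref{static}). We use them to fix the
gauge of $\bar g$.

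\begin{proposition}\label{harmonic}
There is such a transformation with $\partial w\in\cO(q/2)$ for which the
four new coordinates are harmonic with respect to $\bar g$.
\end{proposition}

\begin{proof}
Let $\mathfrak h^{\mu\nu}$ be
$|\det\bar g|^{1/2}\bar g^{\mu\nu}-\eta^{\mu\nu}$, multiplied by a cutoff
function of $r/R$ which vanishes for $r\le R$ and equals $1$ for $r\ge2R$.
It suffices to solve
\[
 \Delta w^\mu=-\partial_i(\mathfrak h^{ij}\partial_jw^\mu+\mathfrak h^{i\mu})
\]
on $\RR^3$. Fix $s>6/q$ and use the norm $\|(1+r)^{q/2}\,\cdot\,\|_{L^s}$.
The weight $(1+r)^{qs/2}$ is in the Muckenhoupt class $A_s$, so the
operators $\partial_i\partial_j\Delta^{-1}$ are bounded in this norm
\cite[Ch.~V]{stein}. As $R\to\infty$, $\mathfrak h$ tends to zero in this
norm and in every $C^m$. For large $R$ a Neumann series therefore gives a
solution for which the norm of $\partial w$ is as small as we wish.
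Interior elliptic estimates on unit balls, applied to $w$ minus its mean
over the ball, give $\partial w\in\cO(q/2)$ and $\sup|\partial w|<1/2$. The
transformation is thus a diffeomorphism.
\end{proof}

From now on we use these coordinates and write again $q$ for $q/2$. Let
$\cR$ denote the frame components of the Riemann tensor of $g$, and put
\[
 B_i=\partial_t\theta_i,\qquad C_i=\partial_t\omega_i,\qquad
 W=\partial_t\cR .
\]
We call $u$ \emph{negligible} if for each $m$ there is an $l$ with
$|u|_m\lesssim r^{-q}|p|_l$. Indices of $p$ and $\partial$ are moved with
$\eta$.

\begin{proposition}\label{TT}
For each $m$ we have
\begin{equation}\label{BCW}
 |B|_m+|C|_m\lesssim|W|_m,\qquad |B|_m\lesssim|p|_{m+3}.
\end{equation}
The quantities $p_{0\mu}$, $\tr p$, $\partial^\nu p_{\mu\nu}$ and
$\Box_\eta p_{\mu\nu}$ are negligible.
\end{proposition}

\begin{proof}
In matrix notation the $(0,i)$ components of the structure equations read
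\[
 \partial_t\theta_i-\partial_iv=-F\theta_i+\omega_iv,\qquad
 \partial_t\omega_i-\partial_iF+[F,\omega_i]=\cR(v,\theta_i).
\]
By (\ref{static}) their $t$-derivatives are
\begin{equation}\label{transport}
 \partial_tB_i=-FB_i+C_iv,\qquad
 \partial_tC_i=-[F,C_i]+\cR(v,B_i)+W(v,\theta_i).
\end{equation}
Since $B$ and $C$ have mean zero and $F,\cR\in\cO(q)$, we get from
(\ref{wirt})
\[
 |B|_m\lesssim r^{-q}|B|_m+|C|_m,\qquad
 |C|_m\lesssim r^{-q}(|B|_m+|C|_m)+|W|_m .
\]
This proves the first inequality. Expressing $\cR$ by the coordinate
components of the curvature and the frame, and using
$\partial_tg=\partial_tp$, we find
$|W|_m\lesssim|p|_{m+3}+r^{-q}|B|_m$. This proves the second.

We have $g_{00}=\eta(v,v)$ and $g_{0i}=\eta(v,\theta_i)$. Thus $p_{00}=0$,
and (\ref{transport}) with the antisymmetry of $C_i$ gives
$\partial_t^2p_{0i}=-\eta(v,FB_i)$. By (\ref{wirt}) and (\ref{BCW}),
$p_{0i}$ is negligible.

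Let $\Ric'_g$ be the linearization of the Ricci tensor at $g$. The vacuum
equations imply $\Ric'_g[\partial_tp]=0$, and $\Ric'_g-\Ric'_\eta$ has
coefficients in $\cO(q)$. Hence, again by (\ref{wirt}),
\[
 2\Ric'_\eta[p]_{\mu\nu}=-\Box_\eta p_{\mu\nu}
 +\partial_\mu\partial^\alpha p_{\alpha\nu}
 +\partial_\nu\partial^\alpha p_{\alpha\mu}-\partial_\mu\partial_\nu\tr p
\]
is negligible. The $00$ component shows that $\partial_t^2\tr p$, and thus
$\tr p$, is negligible. The $0i$ components then show the same for
$\partial^\alpha p_{\alpha i}$, and the remaining ones for $\Box_\eta p$.
\end{proof}

\section{Averaged Einstein equations}

The stationary metric $\bar g$ need not be a vacuum metric. We compare its
Einstein tensor with Isaacson's tensor,
\[
 \cG^{\mu\nu}=|\det\bar g|^{1/2}G^{\mu\nu}(\bar g),\qquad
 \tau_{\mu\nu}=\frac14\sum_{i,j}
 \langle\partial_\mu p_{ij}\,\partial_\nu p_{ij}\rangle .
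\]
The matrix $\tau_{\mu\nu}$ is positive semidefinite. For functions of $x$
we write $u\simeq u'$ if $u-u'=\partial_kJ^k+e$, where
$|J|\lesssim|p|_l^2$ and $|e|\lesssim r^{-q}|p|_l^2$ for some $l$.

\begin{proposition}\label{isa}
We have $|\cG|\lesssim|p|_2^2$ and
\[
 \cG^{00}\simeq\tau_{00}\simeq\delta^{ij}\tau_{ij},\qquad
 \cG^{ij}\simeq\tau_{ij}.
\]
\end{proposition}

\begin{proof}
We expand $0=\Ric(\bar g+p)$ in $p$ and average. The linear term drops out
because its coefficients do not depend on $t$. Therefore
\[
 \Ric(\bar g)=-\langle\Ric^{(2)}[p]\rangle+O(r^{-q}|p|_2^2),
\]
where $\Ric^{(2)}$ is the quadratic part of the Ricci tensor at $\eta$
\cite[\S35.13]{MTW},
\begin{align*}
 2\Ric^{(2)}[p]_{\mu\nu}={}&
 \tfrac12\partial_\mu p^{\alpha\beta}\partial_\nu p_{\alpha\beta}
 +p^{\alpha\beta}\partial_\mu\partial_\nu p_{\alpha\beta}\\
 &+p^{\alpha\beta}\bigl(\partial_\alpha\partial_\beta p_{\mu\nu}
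 -2\partial_\beta\partial_{(\mu}p_{\nu)\alpha}\bigr)
 +\partial^\beta p^\alpha{}_\nu
 (\partial_\beta p_{\alpha\mu}-\partial_\alpha p_{\beta\mu})\\
 &-(\partial_\beta p^{\alpha\beta}-\tfrac12\partial^\alpha\tr p)
 (2\partial_{(\mu}p_{\nu)\alpha}-\partial_\alpha p_{\mu\nu}).
\end{align*}
This gives the bound on $\cG$. Moving a derivative from one factor to the
other changes an average only by a term $\partial_kJ^k$. After at most one
such step, each term in the last two lines contains a negligible factor.
The first line becomes
$-\frac12\partial_\mu p^{\alpha\beta}\partial_\nu p_{\alpha\beta}$, in
which the components $p_{0\alpha}$ are negligible. Hence
$\Ric(\bar g)_{\mu\nu}\simeq\tau_{\mu\nu}$. In the same way
$\eta^{\mu\nu}\tau_{\mu\nu}\simeq
-\frac14\sum\langle p_{ij}\Box_\eta p_{ij}\rangle\simeq0$. Replacing
$\bar g$ by $\eta$ in the trace, the index positions and the determinant
costs $O(r^{-q}|p|_2^2)$, and the assertion follows.
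\end{proof}

We next write $\cG$ as an elliptic Euler--Lagrange expression. For a
$t$-independent metric $\eta+u$ with scalar curvature $\mathrm{Scal}$ and
contracted Christoffel symbols $\Gamma^\mu$ consider
\[
 |\det(\eta+u)|^{1/2}\bigl(-\mathrm{Scal}+\tfrac12\Gamma^\mu\Gamma_\mu\bigr).
\]
Dropping the usual divergence we obtain a Lagrangian $L(u,\partial u)$. It
is a quadratic form in $\partial u$ with coefficients depending smoothly on
$u$, and up to a divergence its leading part is
$\frac14\partial_iu_{\mu\nu}\partial_iu^{\mu\nu}
-\frac18\partial_i\tr u\,\partial_i\tr u$. Let $P(u)$ be its
Euler--Lagrange expression. The linear part of $P(u)$ is
$-\frac12\Delta(u^{\mu\nu}-\frac12\eta^{\mu\nu}\tr u)$. Thus there is a
constant invertible matrix $\mathsf N$ with
\begin{equation}\label{P}
 \mathsf NP(u)=-\Delta u+\partial_i\bigl(b^{ij}(u)\partial_ju\bigr)
 +Q(u)(\partial u,\partial u),\qquad b^{ij}(0)=0,
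\end{equation}
where $b$ and the bilinear form $Q$ are smooth in $u$. The variation of the
term $\Gamma^\mu\Gamma_\mu$ vanishes in harmonic coordinates, so
\begin{equation}\label{PG}
 P(\bar g-\eta)=\cG .
\end{equation}

The Bianchi identity for $\bar g$ contains the force density
$\cG^{\mu\nu}\partial_k\bar g_{\mu\nu}$. The next proposition bounds its
integral without a pointwise bound on $\partial\bar g$. We denote by
$\BB_\varrho$ the ball $|y|<\varrho$ in $\RR^3$.

\begin{proposition}\label{force}
Let $\sigma>2$. Let $u$ be smooth on $\overline{\BB}_3$ with
$\|u\|_{L^\infty(\BB_3)}+\|\partial u\|_{L^\sigma(\BB_3)}\le\varepsilon$,
where $\varepsilon$ is sufficiently small. Then $u=w+z$ on $\BB_1$, with
\begin{equation}\label{wz}
 \|w\|_{C^m(\BB_1)}\lesssim\varepsilon\ \text{ for each }m,\qquad
 \|z\|^2_{H^1(\BB_1)}\lesssim\varepsilon\|P(u)\|_{L^1(\BB_3)} .
\end{equation}
For every smooth vector field $Y$ with compact support in $\BB_1$,
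\begin{equation}\label{selfforce}
 \Bigl|\int P(u)\cdot Y^k\partial_ku\,dy\Bigr|
 \lesssim\varepsilon\|Y\|_{C^1}\|P(u)\|_{L^1(\BB_3)} .
\end{equation}
The constants depend only on $\sigma$ and $m$.
\end{proposition}

\begin{proof}
As in the classical method of harmonic replacement, we compare $u$ with a
solution of $P(w)=0$. Fix $s$ with $3<s<3\sigma/2$. By Fubini's theorem
there is a ball $\BB=\BB_\varrho$, $2<\varrho<3$, with
$\|u\|_{W^{1,\sigma}(\partial\BB)}\lesssim\varepsilon$. On a two-sphere,
$W^{1,\sigma}$ embeds into the trace space $W^{1-1/s,s}$. The harmonic
extension $u_1$ of the boundary values therefore satisfies
$\|u_1\|_{W^{1,s}(\BB)}\lesssim\varepsilon$.

Since $s>3$, we have $W^{1,s}\subset C^{0,1-3/s}$ and
$L^{s/2}\subset W^{-1,s}$. With the inverse of
$\Delta:W_0^{1,s}\to W^{-1,s}$, the map
\[
 w\mapsto u_1+\Delta^{-1}\bigl(\partial_i(b^{ij}(w)\partial_jw)
 +Q(w)(\partial w,\partial w)\bigr)
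\]
is thus a contraction on a ball of radius $O(\varepsilon)$ in
$W^{1,s}(\BB)$. Its fixed point solves $P(w)=0$, an elliptic system in
divergence form with H\"older coefficients. Interior $L^p$ estimates
improve the integrability of $\partial w$ according to
$1/s\mapsto2/s-1/3$. After finitely many steps the Schauder estimates apply
(see \cite{GM}), and we obtain the first part of (\ref{wz}).

The difference $z=u-w$ vanishes on $\partial\BB$ and satisfies
$|z|\lesssim\varepsilon$. We subtract the equations (\ref{P}) for $u$ and
$w$, multiply by $z$ and integrate over $\BB$. This gives
\[
 \|\partial z\|_2^2\lesssim\varepsilon\|P(u)\|_1
 +\varepsilon\|\partial z\|_2^2
 +\|z\,\partial w\|_2\|\partial z\|_2+\|z\,\partial w\|_2^2 .
\]
Since
$\|z\,\partial w\|_2\le\|z\|_6\|\partial w\|_3
\lesssim\varepsilon\|\partial z\|_2$, the second part of (\ref{wz})
follows.

The contribution of $\partial_kw$ to (\ref{selfforce}) is bounded by
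(\ref{wz}). To treat $\partial_kz$ we use on $\BB_1$ the Lagrangian
\[
 \tilde L(y,z,\zeta)=L(w+z,\partial w+\zeta)-L(w,\partial w)
 -L_u(w,\partial w)z-L_{\partial u}(w,\partial w)\zeta .
\]
Its Euler--Lagrange expression at $z$ is $P(w+z)-P(w)=P(u)$. Because $L$ is
quadratic in its second argument and $w$ is bounded in $C^2$, Taylor's
formula gives, for small $z$ and all $\zeta$,
\[
 |\tilde L|+|\tilde L_y|+|\zeta||\tilde L_\zeta|\lesssim|z|^2+|\zeta|^2 .
\]
Integration by parts yields Noether's identity
\[
 \int P(u)\cdot Y^k\partial_kz=
 \int\bigl(\tilde L_{\zeta_i}\cdot\partial_kz\,\partial_iY^k
 -\tilde L\,\partial_kY^k-Y^k\tilde L_{y^k}\bigr).
\]
The right-hand side is $O(\|Y\|_{C^1}\|z\|_{H^1}^2)$, and (\ref{wz})
implies (\ref{selfforce}).
\end{proof}

\section{Asymptotic behavior}

We first show that the oscillating part of the metric decays faster than
any power of $r$. Put $c=q/5$.

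\begin{proposition}\label{decay}
We have $p\in\cO(\infty)$ and $g-\eta\in\cS(c)$.
\end{proposition}

\begin{proof}
Let $A_R=\{R<r<2R\}$, and let $a_*\in[-\infty,3]$ be the infimum of all $a$
with $\int_{A_R}|p|_0^2\,dx=O(R^a)$. For each $m$ we have
$\int_{A_R}|p|_m^2\,dx=O(R^3)$. We cut $p$ off at the scale $R$ and apply
$\|\cdot\|_{H^l}\lesssim\|\cdot\|_{L^2}^{1-l/m}\|\cdot\|_{H^m}^{l/m}$ with
$m$ large. This shows that
\begin{equation}\label{all}
 \int_{A_R}|p|_l^2\,dx=O(R^a)\qquad\text{for all $l$ and all }a>a_* .
\end{equation}
In what follows $a>a_*$. If $\chi$ is supported where $r$ is comparable to
$R$ and $|\chi|+R|\partial\chi|\lesssim1$, then (\ref{all}) gives
\begin{equation}\label{weak}
 u\simeq u'\quad\Longrightarrow\quad\int\chi\,(u-u')\,dx=O(R^{a-q}).
\end{equation}
Moreover, by (\ref{wirt}) and since $p_{0\mu}$ is negligible,
\begin{equation}\label{coerc}
 \int_{A_R}|p|_0^2\,dx\lesssim\int_{A_R}\tau_{00}\,dx+R^{a-q}.
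\end{equation}

For a point $x_0$ with $|x_0|=R$ we put $x=x_0+Ry/8$ and
$u(y)=\bar g(x)-\eta$ for $y\in\BB_4$. Then $|u|\lesssim R^{-q}$, and
$P(u)=(R/8)^2\cG$ by (\ref{PG}). Proposition~\ref{isa} and (\ref{all}) give
\begin{equation}\label{L1}
 \|P(u)\|_{L^1(\BB_4)}\lesssim R^{a-1}.
\end{equation}
We multiply (\ref{P}) by $u$ and by the square of a cutoff function, and
integrate. Since $u$ is small, the nonlinear terms can be absorbed, and we
get
\begin{equation}\label{cacc}
 \int_{\BB_3}|\partial u|^2dy\lesssim R^{-2q}+R^{a-1-q}.
\end{equation}

\emph{Step 1: the energy.} Let $\chi(y)\ge0$ be a cutoff function supported
in $\BB_3$ and equal to $1$ on $\BB_1$. Integrating (\ref{P}) by parts we
find
\[
 \Bigl|\int\chi P(u)\,dy\Bigr|\lesssim R^{-q}+\int_{\BB_3}|\partial u|^2dy
 \lesssim R^{-q}+R^{a-1-q}.
\]
Thus $\int\chi\,\cG^{00}dx=O(R^{1-q}+R^{a-q})$. By Proposition~\ref{isa}
and (\ref{weak}) the same bound holds for $\int\chi\tau_{00}\,dx$. Covering
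$A_R$ by a bounded number of balls and using (\ref{coerc}), we get
$a_*\le\max(1-q,a-q)$ for all $a>a_*$. Therefore
\[
 a_*\le1-q .
\]
A standing wave of amplitude $1/r$ would have $a_*=1$.

\emph{Step 2: conservation of the stress.} Let now $a_*<a<1$ and
$\sigma=2+q/2$. We have $|\partial_yu|\lesssim R$, so (\ref{cacc}) gives
$\int_{\BB_3}|\partial u|^\sigma\lesssim R^{q/2}R^{-q}$. As $\sigma<5/2$,
Proposition~\ref{force} applies with
\begin{equation}\label{eps}
 \varepsilon=O(R^{-c}).
\end{equation}
Let $X=X^k(x)\partial_k$ be supported in $|x-x_0|<R/8$, with
$|\partial^\alpha X|\lesssim R^{1-|\alpha|}$ for $|\alpha|\le2$. The
Bianchi identity gives
$\int\cG^{\mu\nu}(\mathcal L_X\bar g)_{\mu\nu}dx=0$, that is
\[
 2\int\cG^{i\nu}\bar g_{k\nu}\,\partial_iX^k\,dx
 =-\int\cG^{\mu\nu}X^k\partial_k\bar g_{\mu\nu}\,dx
 =-\frac R8\int P(u)\cdot Y^k\partial_ku\,dy
\]
with $Y=8X/R$. By (\ref{selfforce}), (\ref{L1}) and (\ref{eps}) the last
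term is $O(R^{a-c})$. On the left we can replace $\bar g$ by $\eta$, and
then $\cG^{ik}$ by $\tau_{ik}$, with errors $O(R^{a-q})$. Hence
\begin{equation}\label{cons}
 \int\tau_{ik}\,\partial_iX^k\,dx=O(R^{a-c}).
\end{equation}

\emph{Step 3: the virial identity.} Let $\kappa$ be smooth and
nondecreasing, with $\kappa(s)=0$ for $s\le1/2$, $\kappa(s)=s$ on $[1,2]$,
and $\kappa$ constant for $s\ge3$. Put $n=x/r$ and $X=R\kappa(r/R)\,n$. The
matrix
\[
 \partial_iX^k=\kappa'n_in_k+\frac{R\kappa}{r}(\delta_{ik}-n_in_k)
\]
is positive semidefinite, and it is the identity on $A_R$.

We decompose $X=\sum_j X_j$ with a partition of unity adapted to balls
$|x-x_j|<R_j/8$, where $R_j=|x_j|\gtrsim R$ and each dyadic shell contains
a bounded number of the $x_j$. Then
$|\partial^\alpha X_j|\lesssim(R/R_j)R_j^{1-|\alpha|}$. Since $a<1$,
\[
 \sum_j\int|\tau||\partial X_j|\,dx\lesssim\sum_jR\,R_j^{a-1}<\infty .
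\]
We may thus apply (\ref{cons}) term by term and obtain
\[
 \int_{A_R}\delta^{ik}\tau_{ik}\,dx\le\int\tau_{ik}\partial_iX^k\,dx
 \lesssim\sum_jR\,R_j^{a-c-1}\lesssim R^{a-c}.
\]
By Proposition~\ref{isa} and (\ref{weak}) the same bound holds for
$\int_{A_R}\tau_{00}\,dx$. Now (\ref{coerc}) gives $a_*\le a-c$ for all
$a\in(a_*,1)$. This is only possible if $a_*=-\infty$. By (\ref{all}) and
the Sobolev inequality on unit balls, $p\in\cO(\infty)$.

\emph{Step 4: the mean metric.} Write $u=w+z$ as in
Proposition~\ref{force}. The bound (\ref{L1}) now holds for all $a$, so
$\|z\|_{L^2(\BB_1)}$ decays faster than any power of $R$. In addition
$\|z\|_{C^m(\BB_1)}\lesssim R^m$ for each $m$. By interpolation, every
$C^m$ norm of $z$ decays faster than any power. Hence
$\|u\|_{C^m(\BB_1)}\lesssim R^{-c}$, which means $\bar g-\eta\in\cS(c)$.
\end{proof}

To pass from rapid decay to vanishing we need a Carleman estimate. We use a
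convexified logarithmic weight, as is customary for elliptic equations
\cite{hormander}. Put
\[
 \hat g=r^{-2}g,\qquad \delta=c/2,\qquad \psi=\ln r+r^{-\delta}.
\]
Hats refer to $\hat g$. The integrals below are taken over one period with
the volume element of $\hat g$, which is comparable to $r^{-4}dt\,dx$.

\begin{proposition}\label{carleman}
There are $R_1$ and $\beta_1$ such that, uniformly for $\beta\ge\beta_1$
and all $U\in\cO(\infty)$ vanishing for $r\le R_1$,
\[
 \beta\int e^{2\beta\psi}r^{-\delta}\bigl(r^2|\partial U|^2+\beta^2U^2\bigr)
 \lesssim\int e^{2\beta\psi}|\hat\Box U|^2 .
\]
\end{proposition}

\begin{proof}
Let $s=\ln r$, let a prime denote $d/ds$, and put
$\lambda=\psi''/2=\delta^2r^{-\delta}/2$. For $g=\eta$ we have
\[
 \hat g=-r^{-2}dt^2+ds^2+g_{S^2},\qquad
 \hat\nabla^2\psi=\psi'r^{-2}dt^2+2\lambda\,ds^2 .
\]
Since $g-\eta\in\cS(c)$, both formulas hold in general up to errors
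$O(r^{-c})=o(\lambda)$, measured in the Riemannian metric
$\hat e=r^{-2}(dt^2+dx^2)$. As $\psi'\to1$, we get for large $r$
\begin{equation}\label{convex}
 \hat\nabla^2\psi+\lambda\hat g\ge\frac\lambda2\,\hat e,\qquad
 (\hat\nabla^2\psi-\lambda\hat g)(\hat\nabla\psi,\hat\nabla\psi)
 \ge\frac\lambda2 .
\end{equation}
The function $f=\hat\Box\psi+2\lambda$ lies in $-1+\cS(\delta)$, so
$\hat\Box f=O(r^{-\delta})$.

For $V=e^{\beta\psi}U\in\cO(\infty)$ we have
$e^{\beta\psi}\hat\Box U=S_+V-\beta S_-V+2\beta\lambda V$, where
\[
 S_+V=\hat\Box V+\beta^2\hat g(\hat\nabla\psi,\hat\nabla\psi)V,\qquad
 S_-V=2\hat g(\hat\nabla\psi,\hat\nabla V)+fV .
\]
Integration by parts produces no boundary terms, by periodicity and decay.
It gives
\begin{align*}
 -\int S_+V\,S_-V={}&
 2\int(\hat\nabla^2\psi+\lambda\hat g)(\hat\nabla V,\hat\nabla V)\\
 &+\int\Bigl(2\beta^2(\hat\nabla^2\psi-\lambda\hat g)
 (\hat\nabla\psi,\hat\nabla\psi)-\tfrac12\hat\Box f\Bigr)V^2 .
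\end{align*}
With (\ref{convex}) we obtain for large $\beta$
\[
 \int|S_+V-\beta S_-V|^2\ge-2\beta\int S_+V\,S_-V
 \gtrsim\beta\int r^{-\delta}\bigl(r^2|\partial V|^2+\beta^2V^2\bigr).
\]
The right-hand side absorbs $\int|2\beta\lambda V|^2$ for large $\beta$.
The assertion follows from
$e^{\beta\psi}r|\partial U|\lesssim r|\partial V|+\beta|V|$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $g$ be a smooth vacuum metric on $\RR\times\{r>R_0\}$ which has period
$T$ in $t$ and satisfies (\ref{H}). Then for large $r$ there is a timelike
Killing vector $K$ whose flow with parameter $T$ is the translation
$t\to t+T$, and $K-\partial_t$ tends to zero with all derivatives. There
are coordinates, with Jacobian matrix tending to the identity, in which
$K=\partial_t$ and
\begin{equation}\label{mass}
 g_{\mu\nu}-\eta_{\mu\nu}-\frac{2M}{r}\delta_{\mu\nu}\in\cS(3/2)
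\end{equation}
for a constant $M$.
\end{theorem}

\begin{proof}
By (\ref{BCW}) and Proposition~\ref{decay} we have $B\in\cO(\infty)$. We
apply the $t$-independent Lorentz transformation which turns the frame at
$t=0$ into the Gram--Schmidt frame of the present coordinates. This
preserves (\ref{static}) and (\ref{BCW}). Integrating
$\partial_t\theta_i=B_i$ from $t=0$ gives
$\theta^a_\mu-\delta^a_\mu\in\cS(c)$. Hence $\omega\in\cS(1+c)$ and
$\cR\in\cS(2+c)$.

In vacuum the Bianchi identities imply $\nabla^\mu\nabla_\mu\cR=\cR*\cR$,
where $*$ stands for a bilinear expression with constant coefficients. In
the frame this reads
\[
 g^{\mu\nu}\bigl((\partial_\mu+\omega_\mu*)(\partial_\nu+\omega_\nu*)
 -\Gamma^\alpha_{\mu\nu}(\partial_\alpha+\omega_\alpha*)\bigr)\cR=\cR*\cR .
\]
We differentiate with respect to $t$. The $t$-derivatives of the
coefficients are bounded by $B$, $C$ and their first derivatives, and they
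multiply $\cR$ or its derivatives. With the scalar wave operator $\Box_g$
and (\ref{BCW}) we get
\[
 |\Box_gW|_0\lesssim r^{-1-c}|W|_1+r^{-2-c}(|B|_1+|C|_1)
 \lesssim r^{-1-c}|W|_1 .
\]
For $U=rW$ we have $\hat\Box U=r^3\Box_gW-r^3(\Box_gr^{-1})U$, and
$\Box_gr^{-1}=O(r^{-3-c})$. Since $U$ has mean zero, (\ref{wirt}) yields
\begin{equation}\label{diffineq}
 |\hat\Box U|_0^2\lesssim r^{-2c}\,r^2|\partial U|_0^2 .
\end{equation}

Fix $R\ge R_1$ so large that (\ref{diffineq}) holds and $\psi$ increases
for $r\ge R$. Let $\chi(r)$ vanish for $r\le R$ and equal $1$ for
$r\ge R+1$. We apply Proposition~\ref{carleman} to the components of
$\chi U\in\cO(\infty)$ and sum. The weight does not depend on $t$. By
(\ref{diffineq}), the part $r>R+1$ of the right-hand side is therefore
absorbed for large $\beta$. This leaves
\[
 \beta^3e^{2\beta\psi(R+1)}\int_{r>R+1}r^{-\delta}|U|^2
 \lesssim e^{2\beta\psi(R+1)}\int_{R<r<R+1}|\hat\Box(\chi U)|^2 .
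\]
Letting $\beta\to\infty$ we find $W=0$ for $r>R+1$. By (\ref{BCW}) also
$B=0$, and thus $\partial_tg=0$. In the original coordinates this Killing
vector is $K=\Psi_*\partial_t$, with $\Psi$ from Proposition~\ref{frame},
and it has the stated properties.

It remains to derive (\ref{mass}), which is standard. Now $h=g-\eta$ solves
$P(h)=0$, so $h\in\cS(a)$ with $a>0$ implies $\Delta h\in\cS(2+2a)$. A
decaying function with Laplacian in $\cS(2+a')$ lies in $\cS(a')$ if
$0<a'<1$, and in $\mathrm{const}/r+\cS(a')$ if $1<a'<2$. Finitely many
iterations give $h_{\mu\nu}\in m_{\mu\nu}/r+\cS(3/2)$ with constant
$m_{\mu\nu}$. At order $r^{-2}$ the harmonic condition reads
$m_{i\nu}=\frac12\eta_{i\nu}\tr m$, which means
$m_{\mu\nu}=2M\delta_{\mu\nu}$.
\end{proof}

\begin{theorem}\label{helical}
Let $g$ be a smooth vacuum metric on $\RR\times\{r>R_0\}$ which satisfies
(\ref{H}) and has the Killing vector $\xi=\partial_t+\Omega\partial_\phi$,
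$\Omega\ne0$. Then for large $r$ we have $\xi=K+\Omega Z$, where $K$ is the
timelike Killing vector of Theorem~\ref{main}, and $Z$ is a Killing vector
which commutes with $K$, has a $2\pi$-periodic flow and vanishes on a
non-empty axis.
\end{theorem}

\begin{proof}
Theorem~\ref{main} applies with $T=2\pi/|\Omega|$. The flow $\Phi_s$ of
$\xi$ consists of rigid motions of the original coordinates which preserve
$\partial_t$. Hence the Killing vector $Y=(\Phi_s)_*K-K$ tends to zero
together with $\nabla Y$. In the coordinates of (\ref{mass}) let $y_0(R)$
and $y_1(R)$ be the suprema of $|Y|$ and $|\nabla Y|$ over $r\ge R$. The
Christoffel symbols are $O(r^{-2})$, and the Killing equation gives
$|\nabla\nabla Y|\lesssim r^{-3}|Y|$. Radial integration from infinity
yields first $y_1\lesssim R^{-2}y_0$ and then $y_0\lesssim R^{-1}y_0$. Thus
$Y=0$ for large $r$, and $[\xi,K]=0$.

The flows of $\xi$ and $K$ agree at the parameter $T$, so
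$Z=(\xi-K)/\Omega$ has a $2\pi$-periodic flow. It acts by isometries on the
space of orbits of $K$, which is Riemannian and asymptotically euclidean.
Since $Z-\partial_\phi\to0$, the $Z$-orbits through distant points of the
coordinate axis are arbitrarily short. The Riemannian center of mass of
such an orbit is a fixed point. Along the corresponding orbit of $K$, the
vector $Z$ is a constant multiple of $K$. The constant is zero because the
orbits of $K$ are not closed.
\end{proof}

\begin{remark}
Suppose that an exact solution has the asymptotic form of
\cite[section~4]{klein}, with smooth cartesian components and bounded
derivatives. Then (\ref{H}) holds with $q=1$, and by (\ref{mass}) the
curvature is $O(r^{-3})$. The oscillating Weyl scalars of order $1/r$ found
there must therefore vanish, and the ADM mass exists after a change of
coordinates. The regularity assumed here excludes the axis singularity
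which accompanies a NUT parameter.
\end{remark}

\section{Horizons and light cylinder}

We now consider a vacuum spacetime with a complete Killing vector $\xi$ and
an end $\mathcal M_{\rm ext}=\RR\times\{r>R_0\}$ as in
Theorem~\ref{helical}, with $R_0$ large. The domain of outer communication
and the future event horizon are
\[
 \mathcal D=I^+(\mathcal M_{\rm ext})\cap I^-(\mathcal M_{\rm ext}),\qquad
 \mathcal H=\partial\mathcal D\cap I^+(\mathcal M_{\rm ext}).
\]
We speak of a \emph{regular helical spacetime with $N\ge1$ black holes} if
the following conditions hold.
\begin{itemize}
\item[(i)] $\mathcal D$ is globally hyperbolic, and $\mathcal H$ is a
smooth null hypersurface generated by $\xi$.
\item[(ii)] The flow of $\xi$ identifies $\mathcal D\cup\mathcal H$ with
$\RR\times\Sigma$. Here $\Sigma$ is a spacelike hypersurface with boundary
in $\mathcal H$. It is diffeomorphic to $\RR^3$ minus $N$ open balls with
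disjoint closures, and it coincides with $\{t=0\}$ outside a compact set.
\end{itemize}
No condition is imposed on the surface gravities or on the light cylinder.

We will use the following result of Huang, Li and Zhu
\cite[Corollary in section~1]{HLZ}: \emph{the domain of outer communication
of a stationary, asymptotically flat, $I^+$-regular, analytic vacuum black
hole spacetime is isometric to that of a Kerr spacetime, with no assumption
on the connectedness of the horizon.} Asymptotic flatness is meant in a
sense implied by (\ref{mass}). $I^+$-regularity \cite{CC} requires that the
stationary Killing vector is complete, that $\mathcal D$ is globally
hyperbolic, and that $\mathcal D$ contains a connected acausal spacelike
hypersurface whose closure consists of a compact set and asymptotically
flat ends, with a boundary which meets each generator of $\mathcal H$
exactly once. The result rests on the exclusion of axisymmetric equilibria
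of several black holes by Han, Khuri, Weinstein and Xiong \cite{HKWX}; two
holes had been treated by Neugebauer and Hennig \cite{NH}. Both \cite{HLZ}
and \cite{HKWX} are preprints, and sections 2 to 4 do not depend on them.

\begin{theorem}\label{global}
Consider a regular helical spacetime with $N$ black holes whose metric is
analytic in a neighborhood of $\mathcal D\cup\mathcal H$. Then $N=1$, and
$\mathcal D$ is isometric to the exterior of a Kerr black hole.
\end{theorem}

Analyticity at infinity is not assumed.

\begin{proof}
We extend $\Sigma$ by a small collar across its boundary to a hypersurface
$\Sigma'$ transverse to $\xi$, and pull the metric back to
$\RR\times\Sigma'$ with the flow of $\xi$. This is a simply connected
analytic spacetime. By Nomizu's theorem \cite{nomizu,chrusciel}, the
Killing vectors $K$ and $Z$ of Theorem~\ref{helical} extend to all of it.
They commute with each other and with $\xi$, so they annihilate the
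function $g(\xi,\xi)$. This function vanishes on $\mathcal H$. If $Z$ were
transverse to $\mathcal H$ at some point, $g(\xi,\xi)$ would vanish on an
open set, and by analyticity everywhere. This is false in the end, so $Z$
is tangent to $\mathcal H$.

The projection of $Z$ to $\Sigma$ is tangent to $\partial\Sigma$ and has
periodic orbits outside a compact set. It is thus complete, and so is $Z$
on $\mathcal D\cup\mathcal H$. Its flow with parameter $2\pi$ is therefore
defined on a connected $\xi$-invariant open neighborhood of
$\mathcal D\cup\mathcal H$. This map is an isometry which is the identity
near infinity, hence on the whole neighborhood. Let $\mathcal M'$ be the
union of the $Z$-orbits through this neighborhood. On $\mathcal M'$ the
vectors $\xi$, $Z$ and $K=\xi-\Omega Z$ are complete. Future directed
causal curves cross $\mathcal H$ only from $\mathcal D$ to its complement,
so $\mathcal M'$ still has the domain of outer communication $\mathcal D$
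and the horizon $\mathcal H$.

It remains to find an asymptotically flat slice. The projection
$t:\RR\times\Sigma\to\RR$ has a timelike gradient and agrees with the
original time for large $r$. The time $t'$ of (\ref{mass}) satisfies
$d(t'-t)=o(1)$ and $t'-t=o(r)$. Let $\chi$ vanish below $1$ and equal $1$
above $2$. For large $R$ the function $t+\chi(r/R)(t'-t)$ has a timelike
gradient. Its zero set is thus spacelike and acausal in $\mathcal D$. It is
asymptotically flat by (\ref{mass}), and its boundary $\partial\Sigma$
meets each generator once. Hence $(\mathcal M',g,K)$ is $I^+$-regular, and
$\mathcal D$ is a Kerr exterior by \cite{HLZ}. Since $N$ is the second
Betti number of $\mathcal D$, we have $N=1$.
\end{proof}

Without analyticity the symmetry can still be carried inward through the
light cylinder, provided the outer region is foliated by tubes which are
convex for light rays, as the tubes $r=\mathrm{const}$ are in Minkowski
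spacetime.

\begin{proposition}\label{smooth}
Consider a smooth regular helical spacetime. Suppose that there is a smooth
$\xi$-invariant function $\varrho$, negative on $\mathcal H$, such that
$\Sigma\cap\{\varrho\ge0\}$ is a neighborhood of infinity of the form
$[0,\infty)\times S^2$ with first coordinate $\varrho$. Suppose that $\xi$
is timelike on $\mathcal D\cap\{\varrho\le0\}$, and that on
$\{\varrho\ge0\}$ we have $\nabla^2\varrho(V,V)>0$ for all null vectors
$V\neq0$ with $V(\varrho)=g(V,\xi)=0$. Then $\mathcal D$ is stationary and
axisymmetric.
\end{proposition}

\begin{proof}
We use the local extension theorem of Alexakis, Ionescu and Klainerman
\cite{AIK}, in the form of \cite[Proposition~1.1]{alexakis}. Under the
stated condition on $\nabla^2\varrho$, a Killing vector on
$\{\varrho>\varrho_0\}$ which commutes with $\xi$ extends uniquely, with
the same properties, to a neighborhood of each point of
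$\{\varrho=\varrho_0\}$. The local extensions agree on overlaps, and the
level sets are compact modulo the flow of $\xi$. A continuity argument in
$\varrho_0$ thus extends $K$ to a neighborhood of $\{\varrho\ge0\}$. Near
$\mathcal D\cap\{\varrho\le0\}$ the metric is analytic because $\xi$ is
timelike \cite{MzH}. This region is simply connected, so Nomizu's theorem
extends $K$ to $\mathcal D$.

The function $g(\xi,\xi)$ is constant along $Z=(\xi-K)/\Omega$. It vanishes
on $\mathcal H$ and is negative in $\mathcal D$ close to $\mathcal H$, so
no orbit of $Z$ approaches the horizon. As before, $Z$ is complete with a
$2\pi$-periodic flow, and $K$ is complete.
\end{proof}

\begin{remark}
In the situation of Proposition~\ref{smooth} the holes would form an
axisymmetric equilibrium instead of an orbiting system. Such equilibria are
the subject of the non-existence theorems \cite{NH,HKWX}; see also
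\cite{HLLZ}.
\end{remark}

\section{Outlook}

We have shown that a periodic vacuum metric satisfying (\ref{H}) carries no
waves near infinity. A helically symmetric model with standing waves can
therefore not be matched at arbitrarily large radii to a linear solution on
a Minkowski background. The same applies to binary stars, since
Theorems~\ref{main} and \ref{helical} use the vacuum equations only in the
end.

Three questions remain open. First, our proof needs a power rate in
(\ref{H}), both for the harmonic coordinates and to absorb the loss of
derivatives in (\ref{all}). It does not cover convergence to $\eta$ without
such a rate. Second, it should be examined whether the analyticity in
Theorem~\ref{global} and the convexity in Proposition~\ref{smooth} can be
dropped. The convex foliations of ergoregions constructed in
\cite{alexakis} may have an analog outside the light cylinder. Third, our
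results do not exclude solutions with two regular horizons in a spatially
bounded region, or with an end which does not approach Minkowski spacetime.
These appear to be the natural settings for the existence problem posed in
\cite{klein}.

\end{document}
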